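\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}

\begin{document}

\title{Hyperk\"ahler manifolds and Abelian motives}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

In the terminology of Arapura \cite{arapura}, a smooth complex projective variety is {\em weakly motivated by an Abelian variety} if its Andr\'e motive can be built from the motive of one by tensor operations and passage to summands. Every Hodge cycle on every power of such a variety is motivated, and hence absolutely Hodge. Among the examples in \cite{arapura} are the smooth projective moduli spaces of sheaves on K3 surfaces. These are hyperk\"ahler, and one expects the conclusion to hold for all projective hyperk\"ahler manifolds $X$, modular or not. Floccari, Fu and Zhang \cite{ffz} showed that for $b_2(X)>3$ the motivic Galois group of $X$ is the product of the Mumford--Tate group with a {\em defect group} $P(X)$. The expectation is their conjecture that $P(X)$ is trivial.

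The conjecture is known for the four known deformation types, by work of Schlickewei \cite{schlick}, Soldatenkov \cite{sold} and \cite{ffz}. Those proofs deform $X$ to a space constructed from a surface. Without such a construction, the main results available are Andr\'e's theorem for $H^2(X)$ \cite{andre2} and the deformation invariance of $P(X)$ \cite{ffz,sold}. The Mumford--Tate conjecture for arbitrary $X$ was recently proved by Tang--Zou and Ito--Zou \cite{tz,iz}, but this does not produce motivated cycles.

We prove the following, with no hypothesis on the deformation type (theorem \ref{thm:main}). Suppose that $b_2(X)\ge5$ and that $X$ deforms to a manifold with a Lagrangian fibration over $\PP^n$. By the recent preprints \cite{em,openai1,openai2}, the second condition follows from the first. Then {\em the defect group is commutative}, so the motivic Galois group and the Mumford--Tate group have the same derived group. Moreover {\em the defect group is trivial} if $\dim X\le 6$, and it is trivial in any dimension if the fibres are integral away from a curve in the base. In these cases all Hodge cycles on all powers of $X$ are motivated.

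These statements come from a localization theorem (theorem \ref{thm:local}). A hyperk\"ahler rotation turns a Lagrangian fibration $f$ into a special Lagrangian fibration on the members of a maximal degeneration \cite{gw,gtz}. Kontsevich and Soibelman \cite{ks} proposed that such a map should be algebraic in a non-archimedean sense. We prove a form of this which includes the singular fibres, and deduce that the motivic Galois group of the limit acts through endomorphisms of the complex $Rf_*\C$. On the other hand, the summands of $Rf_*\C$ give motives before the rotation. Comparing the two descriptions shows that $P(X)$ acts on each summand by a character.

This falls short of the full conjecture. We cannot show that the character is trivial when the summand has support of dimension and codimension both at least two, and the monodromy along the support moves the components of the fibres. The first such case is in dimension eight. Nothing is claimed about the algebraicity of the cycles.

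\section{Motives}

Varieties are over $\C$, and cohomology is rational unless we say otherwise. Let $G$ be the Tannaka group of Nori motives. Its maximal pro-reductive quotient $G_A$ is the Tannaka group of Andr\'e motives \cite{arapura2,hm}. Fix a Levi splitting $G_A\subset G$. A motive and its semisimplification are then isomorphic as representations of $G_A$.

Let $K\subset G_A$ be the normal subgroup acting trivially on $H^1$ of all Abelian varieties. It acts trivially on a motive exactly when all simple subquotients are of Abelian type. For $X$ smooth and projective, write $G(X)$ and $P(X)$ for the images of $G_A$ and $K$ in $GL(H^*(X))$, and $MT(X)$ for the Mumford--Tate group.

\begin{lemma}\label{lemma:defect}
The group $P(X)$ is trivial if and only if $X$ is weakly motivated by an Abelian variety, and in that case all Hodge cycles on powers of $X$ are motivated. If $X$ is hyperk\"ahler with $b_2>3$, then $P(X)$ is the defect group, and $G(X)=MT(X)\times P(X)$.
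\end{lemma}

\begin{proof}
The equivalence is the definition of $K$. Hodge cycles on Abelian varieties are motivated \cite{andre}, so $MT(X)$ surjects onto $G(X)/P(X)$. This gives the statement about cycles. By \cite{ffz}, $G(X)=MT(X)\times P'$, where the defect group $P'$ is the kernel of the action on a motive of Abelian type. Thus $P(X)\subseteq P'$, and the surjectivity just noted forces equality.
\end{proof}

We use Nori motivic sheaves \cite{im,terenzi,tubach}. They form stable $\infty$-categories with the six operations, weights and a perverse $t$-structure, all compatible with the Betti realization. In particular, for a projective map $f$ from a smooth variety, the perverse cohomology sheaves of $Rf_*\Q$ and their decompositions by support are motivic.

Let $\mathcal Y$ be a projective semistable family over an algebraic curve with local parameter $\tau$, and let $Y$ be the fibre at $\tau=0$. The nearby cycles form a commutative algebra $\Psi$ in motivic sheaves on $Y$ \cite{ayoub,im}. Its Betti realization is $(Rj_*\Q)|_Y$, where $j$ includes the part of $\mathcal Y$ over real $\tau>0$ into the part over $\tau\ge0$. We call $H^*(Y,\Psi)$ the {\em limit motive}.

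\begin{lemma}\label{lemma:lowdeg}
Let $O\subseteq Y$ be Zariski open. Then $K$ acts trivially on $H^1(O,\Psi)$, and on any subquotient of $H^2(O,\Psi)$ whose Hodge types are all of the form $(p,p)$.
\end{lemma}

\begin{proof}
The sheaf $\mathcal H^b\Psi$ has a resolution by sums of constant sheaves $\Q(-b)$ on closed strata of $Y$. Together with the weight spectral sequence, this shows that each simple subquotient of $H^d(O,\Psi)$ is a Tate twist of a summand of $H^a(W)$, with $W$ smooth projective and $a\le d$. Such a summand is of Abelian type if $a\le1$. If $a=2$ and it has type $(1,1)$, it is a Tate motive by the Lefschetz $(1,1)$ theorem.
\end{proof}

\section{Deformations}

We need the deformation invariance of \cite{ffz,sold} in a form which keeps track of the action of $K$ and extends to limits. Write $q$ for the Beauville--Bogomolov form.

\begin{lemma}\label{lemma:flat}
Let $\pi:\mathcal X\to S$ be a smooth projective family of hyperk\"ahler manifolds over a smooth variety. Parallel transport commutes with $K$. If $S$ is a curve, the identification of a nearby fibre with the limit motive at a puncture also commutes with $K$.
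\end{lemma}

\begin{proof}
After a finite \'etale base change there is a Kuga--Satake Abelian scheme $a:\mathcal A\to S$. We can assume that monodromy acts on $R^i\pi_*\Q$ and $R^1a_*\Q$ through representations of the spin group of the primitive part of $H^2$, the second being faithful \cite{ksv,sold}. As a local system, $R^i\pi_*\Q$ is therefore a summand of a sum $\mathcal V$ of tensor powers of $R^1a_*\Q$. So evaluation
$$H^0(S,\mathcal V^\vee\otimes R^i\pi_*\Q)\otimes\mathcal V\to R^i\pi_*\Q$$
is a surjection of motivic local systems. The first factor is a constant motive. The group $K$ acts trivially on the fibres of $\mathcal V$, and on its limits by lemma \ref{lemma:lowdeg}.
\end{proof}

\begin{prop}\label{prop:transport}
If $b_2\ge5$, any parallel transport operator between projective hyperk\"ahler manifolds commutes with $K$, even if the intermediate fibres are not projective.
\end{prop}

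\begin{proof}
Fix a component of Teichm\"uller space, so that all cohomology rings are identified with one ring $H$. Each projective point $X$ gives a representation $r_X:K\to GL(H)$. The period map is surjective, and two points with the same period are inseparable \cite{verbitsky}. For inseparable points, the identity of $H$ is induced by a limit of graphs of isomorphisms \cite{huybrechts}, which is an algebraic cycle. So $r_X$ depends only on the period.

Let $h$ be a rational class with $q(h)>0$. The periods for which $h$ has type $(1,1)$ and lies in the positive cone form a connected domain. The class $h$ is ample on some manifold with a given period in this domain unless it is orthogonal to an MBM class of type $(1,1)$ \cite{av1,markman}. This removes a locally finite union of divisors. On the complement, $r_X$ is locally constant by lemma \ref{lemma:flat} applied to Hilbert schemes. Call its value $r_h$.

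The set $\{q>0\}\subset H^2\otimes\R$ is connected, so it suffices to show that $r_h=r_{h'}$ when $h,h'$ are close to a given point of it. There is a nonempty open set of classes $h''$ with $q(h''),q(h,h''),q(h',h'')>0$ for which the planes $\langle h,h''\rangle$ and $\langle h',h''\rangle$ are hyperbolic. Primitive MBM classes have bounded square \cite{av2}, so their directions are discrete among negative directions. Hence we can choose a rational $h''$ so that, in each plane, the lines orthogonal to the two given generators are not MBM. A very general period orthogonal to $\langle h,h''\rangle$ has this plane as its rational N\'eron--Severi group. It follows that $r_h=r_{h''}$, and likewise $r_{h'}=r_{h''}$.
\end{proof}

\section{Lagrangian fibrations}

Let $X$ be a projective hyperk\"ahler manifold with symplectic form $\sigma$, and let $f:X\to B=\PP^n$ be a Lagrangian fibration. Every component of every fibre $F_b$ is Lagrangian \cite{mat1}. Let $D\subset B$ be the discriminant, and $\kappa$ the Fubini--Study form of a projective embedding of $X$. The sheaf $R^1f_*\OO_X$ is torsion free \cite{kollar}.

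A holomorphic one-form $\alpha$ on an open set $U\subseteq B$ determines a real vector field $v_\alpha$ on $f^{-1}U$ by $\iota_{v_\alpha}\sigma=f^*\alpha$. These fields are holomorphic and vertical, and they commute. Suppose that $a$ is a holomorphic function and the time one flow of $v_{da}$ is the identity. We then get a circle action on $f^{-1}U$ preserving $f$ and $\sigma$, and we call $\Imag a$ an {\em action variable}. A class in $H^1(F_b)$ can be paired with a circle action defined near $F_b$ by evaluating it on an orbit.

\begin{lemma}\label{lemma:action}
Let $Z\subseteq B$ be irreducible of dimension $m$. For $b$ in a dense Zariski open subset of $Z$, the action variables defined near $b$ give an immersion of $Z$ at $b$, and the above pairing has rank at least $2m$.
\end{lemma}

\begin{proof}
By generic smoothness on the strata of $f^{-1}Z$, we can assume that $df(T_xX)\supseteq T_bZ$ for all $x\in F_b$. Choose a small ball $U$ around $b$ with $H^*(f^{-1}U)=H^*(F_b)$. Represent $\gamma\in H^1(F_b,\R)$ by a closed form on $f^{-1}U$. On each smooth fibre there is a unique translation field $v_\gamma$ with $[\iota_{v_\gamma}\kappa]=\gamma$. Over $U-D$ we have $v_\gamma=v_{\alpha_\gamma}$, where the $(1,0)$-form $\alpha_\gamma$ is a constant multiple of $f_*(\sigma\wedge\gamma\wedge\kappa^{n-1})$. This direct image is a closed current on all of $U$ with locally integrable coefficients. So it has type $(1,0)$ and is holomorphic. Thus $v_\gamma$ extends to $f^{-1}U$. If $\gamma$ is rational, a multiple of $v_\gamma$ generates a circle action. By torsion freeness, $\iota_{v_\gamma}\kappa$ and $\gamma$ have the same image in $H^1(f^{-1}U,\OO)$.

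The flows of the fields $v_\alpha$ generate a subgroup of $Aut((F_b)_{red})$. Its Zariski closure $\Gamma$ is connected and commutative, so a closed $\Gamma$-orbit $E$ is an Abelian variety. Let $\kappa_E$ be the flat K\"ahler form in the class of $\kappa|_E$. Since $H^1(E,\R)$ injects into $H^1(E,\OO)$, we have
$$[\iota_{v_\gamma}\kappa_E]=\gamma|_E.$$
The map $H_1(\Gamma,\R)\to H_1(E,\R)$ is onto. Taking slant products of $\kappa$ with loops in $\Gamma$, we see that $H^1(F_b,\R)\to H^1(E,\R)$ is onto as well. So every translation field on $E$ has the form $v_\gamma|_E$.

If $v_\alpha|_E=0$, then $\alpha$ vanishes on $df(T_xX)$ for $x\in E$, and hence on $T_bZ$. It follows that $\dim E\ge m$, and that the $\alpha_\gamma(b)$ span $T_b^*Z$ over $\R$. This gives the immersion. The pairing is $\kappa_E(v_\gamma,v_{\gamma'})$, which has rank $2\dim E$.
\end{proof}

Call a function on $B$ {\em admissible} if it is locally a smooth function of finitely many action variables.

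\begin{cor}\label{cor:dense}
Admissible functions are dense in $C^0(B,\R)$.
\end{cor}

\begin{proof}
Stratify $B$ so that the immersion property holds at every point of every stratum. By the Stone--Weierstrass theorem, it is enough to find, for each $b$, nonnegative admissible functions which are positive at $b$ and have arbitrarily small support. We use descending induction on the dimension $m$ of the stratum $Z$ through $b$.

Choose a small ball $U$ around $b$ whose closure meets no other stratum of dimension $\le m$. Choose a tuple $A$ of action variables near $\overline U$ with $A(b)=0$ and $A\neq0$ on $Z\cap\partial U$. For small $\delta$, the compact set $\partial U\cap\{|A|\le\delta\}$ lies in strata of dimension $>m$. By induction there is an admissible $\theta:B\to[0,1]$ which is $1$ near this set and $0$ at $b$. Let $\xi\ge0$ be a bump function supported in $(-1,1)$ with $\xi(0)=1$. Then $(1-\theta)\xi(|A|^2/\delta^2)$ vanishes near $\partial U$, and we extend it by zero.
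\end{proof}

The decomposition theorem reads
$$Rf_*\Q\cong\bigoplus_{Z,d}IC_Z(\LL_Z^d)[-d].$$
Here $\LL_Z^d$ is a motivic local system of weight $d$ on a dense open subset of $Z$, and $IC_Z(\LL)$ is normalized to restrict to $\LL$. If $i$ is the inclusion of that open subset, then $\LL_Z^d$ is canonically the image of $\mathcal H^di^!Rf_*\Q\to i^*R^df_*\Q$. We call $Z$ a {\em support} if $\LL_Z^*\ne0$. The next statement is a version of Ng\^o's freeness theorem \cite{ngo}, with circle actions in place of a group scheme.

\begin{prop}\label{prop:free}
Let $Z$ be a support of dimension $m$ and codimension $c$. Over a dense open subset of $Z$ the following hold.
\begin{enumerate}
\item $L=\LL_Z^{2c}(c)$ is an Artin local system, and $\LL_Z^d=0$ for $d<2c$.
\item There is a quotient $V$ of $i^*R^1f_*\Q$, of rank $2m$ and weight one, such that cup product gives motivic isomorphisms $L(-c)\otimes\wedge^kV\cong\LL_Z^{2c+k}$.
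\item A class in $H^1(F_b)$ which vanishes on nearby smooth fibres maps to zero in $V_b$.
\item If $Z\neq B$, then $F_b$ is reducible.
\end{enumerate}
\end{prop}

\begin{proof}
The fibres have dimension $n$, so $\LL_Z^d=0$ for $d>2n$. Verdier duality pairs $\LL_Z^d$ with $\LL_Z^{2n+2c-d}$. So the degrees lie in $[2c,2n]$, an interval of length $2m$. Also $\LL_Z^{2c}$ is dual, up to a twist, to a subsystem of $i^*R^{2n}f_*\Q$, which has the components of the fibres as a basis. This gives (1).

The stalk $\LL_b=\LL^*_{Z,b}$ is the image in $H^*(F_b)$ of the cohomology of a neighbourhood of $F_b$ with supports in $f^{-1}Z$. It is therefore an ideal, and it is stable under the slant product $\iota_\lambda$ with any circle action $\lambda$. The $\iota_\lambda$ have degree $-1$, they anticommute, and
$$\iota_\lambda(\gamma x)+\gamma\,\iota_\lambda x=\langle\gamma,\lambda\rangle x,\qquad\gamma\in H^1(F_b).$$
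Let $r$ be the rank of the pairing, and choose $\gamma_1,\ldots,\gamma_r$ dual to circle actions $\lambda_1,\ldots,\lambda_r$. Then $\LL_b$ is a module over a Clifford algebra, so
$$\LL_b=\wedge^*\langle\gamma_1,\ldots,\gamma_r\rangle\otimes\LL_0,\qquad\LL_0=\bigcap_j\ker\iota_{\lambda_j}.$$
We have $r\ge2m$ by lemma \ref{lemma:action}. The range of degrees forces $r=2m$ and $\LL_0=\LL_b^{2c}$. A class pairing to zero with all $\lambda_j$ preserves $\LL_0$ and raises degrees, so it acts by zero. Let $V$ be the quotient of $i^*R^1f_*\Q$ by the annihilator of $\LL_Z^*$. Then (2) and (3) follow. Finally $\LL_Z^{2n}\ne0$, and the constant sheaf $IC_B(\LL_B^{2n})$ also contributes to $H^{2n}(F_b)$. This gives (4).
\end{proof}

\section{Collapsing metrics}

Keep the notation of the last section. Let $\omega_B$ be the Fubini--Study form and $\eta=[f^*\omega_B]$. For small $s>0$, let
$$\omega=f^*\omega_B+s\kappa+dd^c\psi,\qquad\sup\psi=0,$$
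be the Ricci flat form, with metric $g$ and Laplacian $\Delta=\tr_\omega dd^c$. Its volume form, normalized to have mass one, is a multiple $\mu$ of $(\sigma\bar\sigma)^n$ independent of $s$. The letter $C$ denotes varying constants independent of $s$. The following bounds are known \cite{dp,egz,tos1,tos2}:
\begin{equation}\label{eq:known}
|\psi|\le C,\qquad f^*\omega_B\le C\omega,\qquad\operatorname{diam}(X,g)\le C.
\end{equation}
By the Bishop--Gromov and Li--Yau inequalities, the heat kernel of $g$ with respect to $\mu$ is then at most $C\delta^{-2n}$ at time $\delta\le1$.

The metric is hyperk\"ahler. Its three K\"ahler forms are
$$\omega,\qquad\omega_J=\ep\Real\sigma,\qquad\ep\Imag\sigma,$$
where $\ep^2q(\Real\sigma)=q(\eta+s\kappa)$. So $\ep$ is comparable to $\sqrt s$. Let $J$ be the complex structure belonging to $\omega_J$. Our aim is the following.

\begin{prop}\label{prop:hessian}
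If $\phi$ is admissible, then $|dd^c_Jf^*\phi|_g\le C$ on all of $X$.
\end{prop}

The point is that $\omega$ is exponentially close to being invariant under the circle actions. Away from the singular fibres, estimates of this kind are in \cite{gw,djz}. Near them we first need crude bounds on the derivatives of $\psi$.

\begin{lemma}\label{lemma:osc}
There is a smooth function $u$ on $B$, depending on $s$, with $dd^cu\ge-2\omega_B$ and $|\psi-f^*u|\le Cs^{3/4}$.
\end{lemma}

\begin{proof}
Call a set {\em negligible} if its $\mu$-measure is $O(s^N)$ for all $N$. Let $r(b)$ be the distance from $b$ to $D$, normalized to be less than $1/2$. For $b\notin D$, let $\mu_b$ be the Haar probability measure on $F_b$, and $\nu_b$ the probability measure proportional to $\kappa^n$. The $\mu_b$ are the fibre measures of $\mu$. By \L ojasiewicz's inequality, $\nu_b\le Cr^{-C}\mu_b$, the density of $f_*\mu$ is at most $Cr^{-C}$, and $\mu\{r\circ f<\delta\}\le C\delta^{1/C}$. Call $b$ {\em good} if $r(b)\ge\exp(-\log^2s)$. The preimage of the remaining points is negligible.

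Write $\kappa|_{F_b}=\kappa_b+dd^cw_b$ with $\kappa_b$ flat, and let $d_b$ be the diameter of $\kappa_b$. Using charts on a normal crossing resolution of $(B,D)$, the Kobayashi distance in $B-D$ from a fixed point to $b$ is at most $C\log|\log r|+C$. The period map to Siegel space decreases distances. Hence $d_b\le|\log s|^C$ for good $b$.

There is a constant $\alpha>0$, depending only on $n$, such that every $\kappa_b$-plurisubharmonic function $w$ satisfies
$$\int\exp\big(\alpha(\sup w-w)/d_b^2\big)\,d\mu_b\le C.$$
To see this, rescale so that $d_b=1$, lift to $\C^n$, and apply \cite[thm 4.4.5]{hormander} to $w$ plus a quadratic potential. This bounds the integral over the ball of radius $2$. That integral is at least the average over the torus times the volume of the unit ball.

Apply the inequality to $w_b$ and to $\psi/s+w_b$. We get constants $m_b$ with
$$\int\exp\big(\alpha|\psi-m_b|/2sd_b^2\big)\,d\mu_b\le C.$$
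Put $\underline\psi(b)=\int\psi\,d\nu_b$. By Jensen's inequality and the bound on $\nu_b$, we have $|\underline\psi(b)-m_b|\le s|\log s|^C$ for good $b$. Therefore $|\psi-f^*\underline\psi|\le s^{3/4}/2$ outside a negligible set.

Write the positive current $f_*(\kappa^{n+1})/\int_{F_b}\kappa^n$ as $a\omega_B+dd^cp$. Then $dd^c(\underline\psi+sp)\ge-(1+as)\omega_B$. The function $f^*p$ is quasi-plurisubharmonic, hence exponentially integrable. So, for a large constant $C_0$, the function $u_0=\max(\underline\psi+sp,-C_0)$ is uniformly bounded and $2\omega_B$-plurisubharmonic, and
$$|\psi-f^*u_0|\le s^{3/4}\quad\text{outside a negligible set.}$$

Let $u$ be the result of running the heat flow of $\PP^n$ on $u_0$ for time $\delta=s^M$. It is an average of unitary translates of $u_0$, so $dd^cu\ge-2\omega_B$. We also have $u\ge u_0-C\delta$ and $|du|\le C\delta^{-1/2}$. Since $u$ and $u_0$ have the same integral, $\|u-u_0\|_{L^1(B)}\le C\delta$. By the bounds on $f_*\mu$, we can fix $M\ge2$ so large that
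$$\|f^*(u-u_0)\|_{L^1(\mu)}\le s^{2n+1}.$$

The function $\psi$ is $C\kappa$-plurisubharmonic. The submean inequality on coordinate balls of radius $\delta$ gives $\psi\le f^*u+Cs^{3/4}$ everywhere, because negligible sets are still negligible relative to these balls. In the other direction, $\Delta(f^*u-\psi)\ge-C$ by \eqref{eq:known}. So $f^*u-\psi$ is at most $Cs$ plus its average against the heat kernel of $g$ at time $s$. This average is at most $s^{3/4}+Cs^{-2n}s^{2n+1}$.
\end{proof}

\begin{lemma}\label{lemma:crude}
We have $\Lambda^{-1}\kappa\le\omega\le\Lambda\kappa$ with $\Lambda=\exp(Cs^{-1/4})$. For each $j$, $\|\psi\|_{C^j(\kappa)}\le\exp(C_js^{-1/4})$.
\end{lemma}

\begin{proof}
We follow the method of \cite{tos2}. The Chern--Lu inequality gives $\Delta\log\tr_\omega\kappa\ge-C_1\tr_\omega\kappa$, while $\Delta(\psi-f^*u)\le C-s\tr_\omega\kappa$. Hence
$$Q=\log\tr_\omega\kappa-(C_1+1)(\psi-f^*u)/s$$
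satisfies $\Delta Q\ge\tr_\omega\kappa-C/s$. At a maximum of $Q$ we have $\tr_\omega\kappa\le C/s$. Lemma \ref{lemma:osc} now bounds $\tr_\omega\kappa$ by $\Lambda$ everywhere. The volume form of $\omega$ is comparable to $s^n\mu$, which gives the opposite inequality.

For $S=|\nabla^\kappa\omega|^2_\omega$, the computations of Calabi and Yau \cite{yau} give
$$\Delta S\ge-\Lambda^C(S+1),\qquad\Delta\tr_\kappa\omega\ge\Lambda^{-C}S-\Lambda^C.$$
So $S\le\Lambda^C$ by the maximum principle. Schauder estimates on balls of radius $\Lambda^{-C}$ bound each higher derivative by a power of $\Lambda$.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:hessian}]
Let $A=f^*\Imag a$ be an action variable over a ball $U$, and $v=v_{da}$. We work over relatively compact subsets of $U$. By \eqref{eq:known}, $|dA|_g\le C$. By the chain rule and compactness of $B$, it suffices to bound $dd^c_JA$.

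We have $\iota_v(\ep\Imag\sigma)=\ep\,dA$. The quaternion relations then give
$$|v|_g=\ep|dA|_g\le C\ep,\qquad\ep\,dA\circ J=-\iota_v\omega.$$
So $dd^c_JA$ is a constant multiple of $\ep^{-1}L_v\omega$.

Let $\bar\kappa$ be the average of $\kappa$ under the circle. The $(0,1)$ part of $\iota_v(\kappa-\bar\kappa)$ is $\bar\partial$-closed, and it is exact on smooth fibres. By torsion freeness it is exact on $f^{-1}U$. Hence $L_v\kappa=d\iota_v(\kappa-\bar\kappa)=dd^cw_0$ for a smooth function $w_0$. We can assume that $w_0$ has mean zero on orbits. Put $w=sw_0+v\psi$. Then $dd^cw=L_v\omega$, and $w$ has mean zero on orbits. Since $v$ preserves the volume form, $\Delta w=0$.

Let $\theta$ be the pullback of a cutoff function on $U$ which equals $1$ on a smaller ball $U'$. Put $\xi=e^{\alpha\theta/\ep}-1$, with $\alpha>0$ to be chosen. Poincar\'e's inequality on the orbits, followed by Caccioppoli's inequality, gives
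$$\int\xi^2w^2\le C\ep^2\int\xi^2|dw|^2\le C\ep^2\int|d\xi|^2w^2\le C\alpha^2\int_{\theta>0}(\xi+1)^2w^2.$$
For small $\alpha$ the term in $\xi^2$ can be absorbed on the left. Thus
$$\int_{f^{-1}U'}w^2\,d\mu\le Ce^{-2\alpha/\ep}\sup_{\theta>0}w^2.$$
Now $1/\ep$ is comparable to $s^{-1/2}$, which dominates $s^{-1/4}$. Interpolating with the bounds of lemma \ref{lemma:crude}, we get $|L_v\omega|_g\le e^{-1/C\ep}$ over a smaller ball. This is more than enough.
\end{proof}

\section{Localization}

Assume from now on that $b_2\ge5$, that $h=[\Real\sigma]$ is integral, and that $[\Imag\sigma]$ is a real multiple of a rational class. We call such a fibration {\em special}. The manifold $(X,J)$ is then polarized by $h$.

\begin{lemma}\label{lemma:family}
After replacing $\sigma$ by an integer multiple, there are a smooth affine curve $S$, a local parameter $t$ at one of its punctures, and a smooth family $\mathcal X\subset\PP^M\times S$ with the following properties. For small $s$, $(X,J,h)$ is isomorphic to $(X_t,\OO(1))$ for some $t=t(s)$. We have $t(s)\to0$ and $|\log|t(s)||\le C/\ep$. The monodromy on $H^2$ around $t=0$ has a Jordan block of size three.
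\end{lemma}

\begin{proof}
The period of $(X,J)$ is $\ep[\Imag\sigma]+i(\eta+s\kappa)$. It lies in the complexification of the rational space $T\subset h^\perp$ spanned by $\eta$, $\kappa$ and the line through $[\Imag\sigma]$. This space has signature $(2,1)$, so the periods lie on a modular curve, and the isotropic class $\eta$ defines a cusp. The ratio of the pairings of the period with $[\Imag\sigma]$ and with $\eta$ is a coordinate on the half plane. It is purely imaginary, of size comparable to $\ep/s$, and hence to $1/\ep$.

By the global Torelli theorem, the moduli space of polarized manifolds is Zariski open in the arithmetic quotient of the period domain \cite{markman}. It is also the quotient of an open subset of a Hilbert scheme. Take for $S$ a curve in this Hilbert scheme dominating the modular curve, with a puncture over the cusp.
\end{proof}

Identify $(X,J)$ with $X_t$. For a tuple $p=(p_i)$ of homogeneous polynomials, write $|p|^2=\sum|p_i|^2$. The next lemma is a uniform version of Demailly's approximation theorem \cite{demailly1}.

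\begin{lemma}\label{lemma:bergman}
Let $\phi$ be admissible, with $|dd^c_Jf^*\phi|\le\omega_J/2$ for all small $s$. There is a constant $C$ with the following property. For each large $\ell$, and $s$ small depending on $\ell$, there are tuples $p,p^0$ of polynomials of degree $\ell$, each restricting to a basis of $H^0(X_t,\OO(\ell))$, such that
$$\Big|\log\frac{|p|^2}{|p^0|^2}-\frac{\ell f^*\phi}{\ep}\Big|\le\frac C\ep\quad\text{on }X_t.$$
The tuple $p^0$ is independent of $\phi$.
\end{lemma}

\begin{proof}
Choose a metric $\|\cdot\|$ on $\OO(1)$ whose curvature is the Ricci flat form $\Real\sigma=\omega_J/\ep$. By Li's uniform estimate for polarized Calabi--Yau degenerations \cite{li}, we can scale it so that its ratio to the Fubini--Study metric lies between $|t|^{\pm C}$, and hence between $e^{\pm C/\ep}$. The metric $\|\cdot\|_\phi^2=\|\cdot\|^2e^{-f^*\phi/\ep}$ has curvature between $\omega_J/2\ep$ and $3\omega_J/2\ep$. Let $p$ be an orthonormal basis of $H^0(X_t,\OO(\ell))$ for this metric and the measure $\mu$. Let $p^0$ be such a basis for $\phi=0$. It suffices to prove that
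$$e^{-C/\ep}\le\sum_i\|p_i\|_\phi^2\le e^{C/\ep}$$
with $C$ independent of $\ell$. The sum at $x$ is the maximum of $\|e(x)\|^2_\phi$ over sections $e$ of $L^2$ norm one.

For any section $e$ we have $\Delta\|e\|_\phi^2\ge-(C\ell/\ep)\|e\|_\phi^2$. The heat kernel estimate therefore bounds the sum by $C(\ell/\ep)^{2n}$. This gives the upper bound.

For the lower bound, fix $x$. Choose $2n$ linear forms of bounded norm which cut out on $X_t$ a reduced finite set containing $x$, and whose differentials at $x$ are nearly orthonormal for the Fubini--Study form $\omega_{FS}$. Give $\OO(\ell)$ the product of the Fubini--Study metric on $\OO(2n+1)$ and the metric $\|\cdot\|_\phi$ on the remaining factors. Its curvature is at least $(2n+1)\omega_{FS}$. The canonical bundle is trivial, so the Ohsawa--Takegoshi theorem \cite{demailly2} gives a section $e$ of length one at $x$ with squared $L^2$ norm at most $C(\mu/\omega_{FS}^{2n})(x)$. By \L ojasiewicz's inequality this is at most $|t|^{-C}$. The metric we used differs from $\|\cdot\|_\phi$ on only $2n+1$ factors, and so by at most $e^{C/\ep}$.
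\end{proof}

We can now localize the action of the Galois group. The motivic structures on the groups $H^*(F_b)$ below are not those of the algebraic varieties $F_b$.

\begin{thm}\label{thm:local}
Let $f:X\to B$ be special. The rings $H^*(X)$ and $H^*(F_b)$, $b\in B$, can be made into graded algebras in Nori motives so that the following hold.
\begin{enumerate}
\item The resulting motive $H_{lim}$ on $H^*(X)$ has only Hodge types $(p,p)$. The action of $K$ on it agrees with the action on the motive of $X$.
\item Each $H^d(F_b)$ is a quotient of a motive $H^d(O,\Psi)$ as in lemma \ref{lemma:lowdeg}.
\item For each $\gamma\in G(\C)$ there is an endomorphism $\tilde\gamma$ of $Rf_*\C$, in the derived category of sheaves on $B$, which induces the action of $\gamma$ on $H_{lim}$ and on all stalks $H^*(F_b)$.
\end{enumerate}
\end{thm}

\begin{proof}
Triangulate $B$ so that $Rf_*\Q$ is constructible. Let $x_v$ be the barycentric coordinate of a vertex $v$. For $0\le a<1/(2n+1)$, the sets $U_v^a=f^{-1}\{x_v>a\}$ cover $X$. For any family of sets indexed by vertices, a subscript $I$ will denote the intersection over $v\in I$. The set $U_I^a$ is nonempty exactly when $I$ is a simplex. The diagram
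$$\mathcal K:I\mapsto R\Gamma(U_I^a,\Q)$$
on the poset of simplices is independent of $a$, via restriction maps. It corresponds to $Rf_*\Q$ under the equivalence between constructible complexes and diagrams on this poset \cite[\S8.1]{kash}. Its values compute the stalks, and its homotopy limit computes $H^*(X)$.

Fix $0<a<a'<1/(2n+1)$. By corollary \ref{cor:dense}, we can approximate $x_v-a/2$ and $x_v-(a+a')/2$ by admissible functions. By proposition \ref{prop:hessian}, lemma \ref{lemma:bergman} applies to small positive multiples of them. Take $\ell$ large. For all small $s$ we obtain tuples $p_v,p'_v,p^0$ such that the sets
$$T_v^-=\{|p_v|\ge|p^0|\},\qquad T_v^+=\{|p_v|>|t||p^0|\},$$
and the sets $T_v'^{\pm}$ defined in the same way by $p_v'$, satisfy
\begin{equation}\label{eq:nest}
U_v^{a'}\subseteq T_v'^-\subseteq T_v'^+\subseteq U_v^a\subseteq T_v^-\subseteq T_v^+\subseteq U_v^0.
\end{equation}

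The parameter $t$ and the coefficients of all the tuples form a point of $S\times\C^N$, with $N$ independent of $s$. The subsets $T_v^\pm$, $T_v'^\pm$ and $\{p^0=0\}$ of $X_t$ depend semialgebraically on this point. By Hardt's theorem \cite{bcr}, $S\times\C^N$ is a finite union of connected semialgebraic sets over each of which the family, together with these subsets, is topologically trivial. One of these sets contains our point for a sequence $s\to0$. Fix one $s$ in the sequence. By the curve selection lemma, the same set contains a semialgebraic arc along which $t\to0$. The trivialization identifies the fibres over the arc, and their subsets, with those in \eqref{eq:nest}.

The coordinates of the arc are algebraic Puiseux series. So the arc is the ray $\tau>0$ in a complex algebraic curve with local parameter $\tau$, which maps to $S\times\C^N$ away from $\tau=0$. After extracting a root of $\tau$, the pulled back family has a semistable model $\mathcal Y$ on which all the maps $(p_v:p^0)$ and $(p'_v:p^0)$ are morphisms. Let $Y$ be its special fibre, and put $H_{lim}=H^*(Y,\Psi)$.

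The identification of $H^*(X)$ with $H_{lim}$ is given by parallel transport along a twistor line and then in algebraic families, followed by passage to the limit. It commutes with $K$ by proposition \ref{prop:transport} and lemma \ref{lemma:flat}. The monodromy on $H^2$ is maximally unipotent, so the limit is of Hodge--Tate type in all degrees \cite{sold2}. This proves (1).

Let $O_v\subseteq Y$ be the Zariski open set where the $p_v$ coordinates of the morphism $(p_v:p^0)$ do not all vanish. Define $O'_v$ similarly. Each point of $Y$ is a limit of points over $\tau>0$. So \eqref{eq:nest} shows that the $O_v'$ cover $Y$, that $O'_v\subseteq O_v\cap\{|p_v|\ge|p^0|\}$, and that $O_I$ is empty unless $I$ is a simplex. We claim that restriction from $T_I^+$ to $T_I^-$ factors naturally and multiplicatively as
$$R\Gamma(T_I^+,\Q)\to R\Gamma(O_I,\Psi)\to R\Gamma(T_I^-,\Q).$$
Indeed, let $\mathcal T_I^\pm$ be the union of the sets $T_I^\pm$ over $0<\tau<\delta$. It is a product, so it has the same cohomology as $T_I^\pm$. Since $t\to0$, the set $\mathcal T_I^+\cup O_I$ is a neighbourhood of $O_I$ in the part of $\mathcal Y$ over $\tau\ge0$. This gives the first map. The closure of $\mathcal T_I^-$ is proper over $[0,\delta)$ and meets $Y$ inside $O_I$. Restriction to this compact subset of $O_I$, followed by proper base change, gives the second map.

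The diagrams $\mathcal N:I\mapsto R\Gamma(O_I,\Psi)$ and $\mathcal N':I\mapsto R\Gamma(O'_I,\Psi)$ take values in the derived category of Nori motives. From \eqref{eq:nest} we obtain multiplicative maps of their realizations
$$\mathcal K\xrightarrow{\ \alpha\ }\mathcal N\xrightarrow{\ \beta\ }\mathcal K\xrightarrow{\ \alpha'\ }\mathcal N'\xrightarrow{\ \beta'\ }\mathcal K.$$
Here $\beta\alpha$ and $\beta'\alpha'$ are the identity, and $\alpha'\beta$ is restriction from $O_I$ to $O_I'$, which is motivic. On cohomology, $\beta$ is therefore surjective, and its kernel equals that of $\alpha'\beta$, which is a submotive. This makes each $H^*(\mathcal K_I)$ a quotient of $H^*(O_I,\Psi)$ as an algebra in motives, proving (2).

An element $\gamma\in G(\C)$ is an automorphism of the fibre functor, so it acts on the diagram $\mathcal N\otimes\C$. Put $\tilde\gamma=\beta\gamma\alpha$. On stalks this is the quotient action. On homotopy limits, $\alpha$ and $\beta$ are the identification of $H^*(X)$ with $H_{lim}$ and its inverse, by Mayer--Vietoris. This proves (3).
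\end{proof}

\section{Application to the defect group}

Let $f:X\to B$ be special, and give $H^*(X)$ the motivic structure of the variety $X$. The perverse filtration is motivic, and its associated graded is the sum, over the supports $Z$, of the motives
$$M_Z=\bigoplus_kH^*\big(B,IC_Z(L\otimes\wedge^kV)\big)(-c),$$
with $L,V,c$ as in proposition \ref{prop:free}. Since $K$ is pro-reductive, $H^*(X)\cong\bigoplus M_Z$ as representations of $K$. Write $L\otimes\C=\bigoplus\rho\otimes N_\rho$, with the $\rho$ irreducible and distinct. The algebra $End(L)\otimes\C=\prod End(N_\rho)$ acts on $M_Z\otimes\C$ and splits it into isotypic parts $M_{Z,\rho}$.

\begin{thm}\label{thm:scalar}
The group $K$ acts on each nonzero $M_{Z,\rho}$ by a character. The character is trivial if $\rho$ is trivial, or if $Z$ has codimension at most one.
\end{thm}

\begin{proof}
Let $\gamma\in G(\C)$. The endomorphism $\tilde\gamma$ of theorem \ref{thm:local} preserves the perverse filtration, and the decomposition of the perverse cohomology sheaves by support. So its action on $M_Z$ is determined by its action on $\LL_Z^*\subseteq i^*R^*f_*\C$. That action respects cup products. Hence it has the form $\tilde\gamma|_L\otimes\wedge^*(\tilde\gamma|_V)$.

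Suppose that $\gamma\in K(\C)$. By lemma \ref{lemma:lowdeg}, $\gamma$ acts trivially on each $H^1(F_b)$, so $\tilde\gamma|_V=1$. By theorem \ref{thm:local}(1), $\gamma$ therefore acts on $M_Z$ through the element $\tilde\gamma|_L$ of $\prod End(N_\rho)$. On the other hand $L$ is Artin, so all its endomorphisms are motivic, and their action on $M_Z$ commutes with $\gamma$. Thus $\tilde\gamma|_L$ is a scalar on $N_\rho$ whenever $M_{Z,\rho}\neq0$. This is the required character.

If $\rho$ is trivial, then $M_{Z,\rho}$ contains the Tate motive $H^0(B,IC_Z(\Q))(-c)$, so the character is trivial. This includes the case $Z=B$.

Now let $c=1$. Let $u\in G_A(\C)$ be the element acting on Hodge type $(p,p')$ by $z^{p-p'}$, where $z\in U(1)$ has infinite order. It acts trivially on $H_{lim}$, and semisimply on all stalks. We claim that $\tilde u|_V=1$.

The subsheaf $\mathcal R\subseteq R^1f_*\C$ of $\tilde u$-invariants is a direct summand, and $\tilde u-1$ is invertible on its complement. The class of $\sigma$ vanishes on a resolution of each fibre. So its restriction to the fibre lies in $F^2\cap W_1=0$. Thus $h$ vanishes on all fibres, and defines a class in $H^1(B,R^1f_*\C)$. This class is fixed by $\tilde u$, so it lies in $H^1(B,\mathcal R)$. By multiplicativity of the Leray spectral sequence, the nonzero class $h^{2n}$ comes from $H^{2n}(B,\wedge^{2n}\mathcal R)$. The sheaf $\wedge^{2n}\mathcal R$ therefore cannot be supported on $D$, and so $\mathcal R=R^1f_*\C$ over $B-D$. The claim now follows from proposition \ref{prop:free}(3).

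Since $\tilde u$ is trivial on $M_Z$ and on $V$, it is trivial on $N_\rho$ whenever $M_{Z,\rho}\ne0$. The set of such $\rho$ is Galois stable, so their isotypic components add up to a rational subsystem $L'\subseteq\LL_Z^2$. Its stalk $L'_b\subseteq H^2(F_b)$ is preserved by every $\tilde\gamma$, and is therefore a submotive. As $u$ acts trivially on it, it has only Hodge types $(p,p)$. By lemma \ref{lemma:lowdeg}, $K$ acts trivially on $L'_b$, and hence on $M_Z$.
\end{proof}

\begin{cor}\label{cor:monodromy}
If $L$ has trivial monodromy for every support with $2\le\dim Z\le n-2$, then $P(X)$ is trivial.
\end{cor}

\begin{proof}
Let $H'\subseteq H^*(X)$ be the sum of the nontrivial isotypic components for $K$. It is a submotive, because $K$ is normal in $G_A$. By the theorem, only supports $Z$ of dimension one can contribute to it. For such a $Z$, the motive $H^j(B,IC_Z(L\otimes\wedge^kV))$ is of Abelian type unless $j=k=1$. Indeed $\wedge^0V$ and $\wedge^2V$ are Artin up to a twist, while for $k=1$ and $j=0,2$ we get, up to a twist, a summand of $H^1$ of a smooth projective variety. For $j=k=1$ we get a summand of $H^2$ of a smooth projective variety.

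Thus $H'$ lies in $H^{2n}(X)$, and $H'(n-1)$ is a summand of an $H^2$. The group $K$ fixes $H^2(X)$ \cite{andre2}, so $H'$ is stable under multiplication by $\sigma$ and $\bar\sigma$. For degree reasons it is killed by both. Hard Lefschetz for $\sigma$ and $\bar\sigma$ then shows that $H'$ has type $(n,n)$. By the Lefschetz $(1,1)$ theorem it is a Tate motive, and so it is zero.
\end{proof}

\begin{thm}\label{thm:main}
Let $X$ be a projective hyperk\"ahler manifold of dimension $2n$ with $b_2\ge5$. Suppose that $X$ is deformation equivalent to a manifold with a Lagrangian fibration $f$ over $\PP^n$.
\begin{enumerate}
\item The defect group $P(X)$ is commutative.
\item It is trivial if $\dim X\le6$.
\item It is trivial if the fibres of $f$ are integral outside a closed subset of $\PP^n$ of dimension at most one.
\end{enumerate}
\end{thm}

\begin{proof}
By Matsushita \cite{mat2}, $f$ deforms, with base $\PP^n$, to all small deformations on which $\eta$ remains of type $(1,1)$. Among these, the periods whose real and imaginary parts span a rational plane are dense. The corresponding manifolds are projective, and after scaling $\sigma$ their fibrations are special. The hypothesis of (3) is preserved by small deformations, since integrality is an open condition in flat proper families. By proposition \ref{prop:transport}, we can therefore assume that $f$ is a special fibration on $X$ itself.

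Now (1) follows from theorem \ref{thm:scalar}. Statement (2) follows from corollary \ref{cor:monodromy}, whose hypothesis is empty for $n\le3$. Statement (3) follows from the same corollary and proposition \ref{prop:free}(4).
\end{proof}

Combining this with lemma \ref{lemma:defect} gives:

\begin{cor}
For $X$ as in the theorem, $G(X)$ and $MT(X)$ have the same derived group. After extending coefficients to $\overline\Q$, the motive of $X$ is a sum of tensor products of motives of Abelian type with motives of rank one.
\end{cor}

\begin{cor}
In cases (2) and (3), $X$ is weakly motivated by an Abelian variety, and $G(X)=MT(X)$. All Hodge cycles on all powers of $X$ are motivated, and therefore absolutely Hodge.
\end{cor}

Finally we remove the hypothesis on $f$. This is the only place where the following two recent results are used. A nontrivial nef line bundle with $q=0$ on a hyperk\"ahler manifold is semiample and defines a Lagrangian fibration \cite{em,openai1}. The base of a projective Lagrangian fibration is a projective space \cite{openai2}. When $b_2\ge5$, Meyer's theorem provides an isotropic integral class, and these results imply that $X$ deforms to a Lagrangian fibration over $\PP^n$ \cite[prop 2.1]{fwz}.

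\begin{cor}
Granting these results, every projective hyperk\"ahler manifold with $b_2\ge5$ has commutative defect group. If its dimension is at most six, it is weakly motivated by an Abelian variety, and all Hodge cycles on its powers are motivated.
\end{cor}

\end{document}
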